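\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Sharp decay beyond the Hardy endpoint]
      {Real scalar potentials and the sharp decay beyond the Hardy uncertainty
       endpoint for Schr\"odinger evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Fu and Sun recently found a real, compactly supported potential for which a nonzero
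Schr\"odinger wave is square integrable against the critical Hardy weight $e^{|x|^2/4}$ at
times $0$ and $1$. We determine how far this weight can be increased. In every dimension,
such a wave exists for the weight $\exp\bigl(\frac{|x|^2}{4}(1+\kappa\log^{-2}(e+|x|))\bigr)$
if and only if $\kappa\le\pi^2/32$. For more general weights, existence is equivalent to the
nonoscillation of an explicit ordinary differential equation. The potentials we construct are
real, smooth, arbitrarily small and supported in any prescribed ball, while the uniqueness
statement covers the whole class of Escauriaza, Kenig, Ponce and Vega. We also show that
boundedness of the potential alone gives no uncertainty principle: for a suitable bounded real
potential, a nonzero solution is compactly supported at both times.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

Let $n\ge1$. We study the equation
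\begin{equation}\label{eq:schr}
  i\partial_tu+\Delta u=V(x,t)\,u\qquad\text{on }\R^n\times[0,1],
\end{equation}
where $V$ is bounded. A solution is a function in $C([0,1];L^2(\R^n))$ that satisfies
\eqref{eq:schr} in the sense of distributions. When $V=0$, the $L^2$ form of Hardy's
uncertainty principle \cite{Hardy,CP} says that
\begin{equation}\label{eq:gauss}
  e^{\gamma|x|^2}u(\cdot,0),\ e^{\gamma|x|^2}u(\cdot,1)\in L^2(\R^n)
\end{equation}
implies $u\equiv0$ if $\gamma\ge\frac14$. Escauriaza, Kenig, Ponce and Vega
\cite[Thm.~1]{EKPV-Duke}, improving on \cite{EKPV-JEMS}, reached the same conclusion for
$\gamma>\frac14$ and all bounded complex potentials such that
\begin{equation}\label{eq:class}
\begin{gathered}
  \lim_{R\to\infty}\int_0^1\|V(\cdot,t)\|_{L^\infty(|x|>R)}\,dt=0,\qquad\text{or}\\
  V=V_1(x)+V_2(x,t)\ \text{ with $V_1$ real and }e^{\gamma|x|^2}V_2\in L^\infty .
\end{gathered}
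\end{equation}
From now on $\gamma=\frac14$. In this case \cite[Thm.~3]{EKPV-Duke} shows that
\eqref{eq:gauss} and \eqref{eq:class} imply
\begin{equation}\label{eq:persist}
  \sup_{0\le t\le1}\|e^{|x|^2/4}u(\cdot,t)\|_2<\infty,
\end{equation}
and \cite[Thm.~2]{EKPV-Duke} gives a nonzero solution with a complex potential. The survey
\cite{EKPV-BAMS} asked whether the potential can be real. Cassano and Fanelli \cite{CF} gave
a real example with a magnetic field. Fu and Sun \cite[Thm.~1.1]{FS} then answered the
question with a smooth, real, compactly supported scalar potential. Their theorem is stated
for $n=1$, and they indicate the extension to all $n$.

In the examples of \cite{EKPV-Duke,FS}, the solution beats the critical Gaussian by a power
of $|x|$. The uniqueness theorem requires a gain of $e^{\varepsilon|x|^2}$. Our purpose is to
locate the transition between the two exactly.

Call $\eta\in C^1([1,\infty))$ \emph{admissible} if, for some $c,C>0$,
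\[
  c\rho^{-2}\le\eta(\rho)\le C\rho^{-2},\qquad|\eta'(\rho)|\le C\rho^{-3}.
\]
For such $\eta$ we strengthen \eqref{eq:gauss} to
\begin{equation}\label{eq:weights}
  e^{\Phi}u(\cdot,0),\ e^{\Phi}u(\cdot,1)\in L^2(\R^n),\qquad
  \Phi(x)=\frac{|x|^2}{4}\Bigl(1+\eta\bigl(\log(e+|x|)\bigr)\Bigr).
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge1$ and let $\eta$ be admissible. The following are equivalent.
\begin{enumerate}
\item[\textup{(i)}] The equation
\begin{equation}\label{eq:ode}
  \varphi''+\frac{8}{\pi^2}\,\eta\,\varphi=0
\end{equation}
is nonoscillatory, that is, it has a solution that is positive for all large $\rho$.
\item[\textup{(ii)}] For every open ball $B\subset\R^n$, every integer $k\ge0$ and every
$\varepsilon>0$, there is a potential $V\in C^\infty(\R^n\times[0,1];\R)$, supported in
$B\times[0,1]$ and with $\|V\|_{C^k}<\varepsilon$, for which \eqref{eq:schr} has a nonzero
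solution $u\in C^\infty([0,1];\mathcal S(\R^n))$ satisfying \eqref{eq:weights}.
\item[\textup{(iii)}] For some bounded complex potential, \eqref{eq:schr} has a nonzero
solution satisfying \eqref{eq:weights} and
\begin{equation}\label{eq:apriori}
  \sup_{0\le t\le1}\|e^{\lambda x_1}u(\cdot,t)\|_2<\infty\qquad\text{for every }\lambda>0 .
\end{equation}
\end{enumerate}
\end{theorem}

By \eqref{eq:persist}, condition \eqref{eq:apriori} follows from \eqref{eq:weights} whenever
$V$ satisfies \eqref{eq:class}. The Euler equation $\varphi''+c\rho^{-2}\varphi=0$ is
nonoscillatory exactly when $c\le\frac14$. Taking $\eta=\kappa\rho^{-2}$, we therefore obtain
the following sharpening of both the example of \cite{FS} and the uniqueness theorem of
\cite{EKPV-Duke}.

\begin{corollary}\label{cor:const}
Let $\kappa>0$ and
\[
  \Phi(x)=\frac{|x|^2}{4}\Bigl(1+\frac{\kappa}{\log^2(e+|x|)}\Bigr).
\]
If $\kappa\le\pi^2/32$, then \eqref{eq:weights} holds for a nonzero smooth solution whose
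potential is real, smooth, arbitrarily small and supported in a prescribed ball. If
$\kappa>\pi^2/32$ and the bounded potential $V$ satisfies \eqref{eq:class}, then
\eqref{eq:weights} implies $u\equiv0$.
\end{corollary}

It is natural to ask whether uniqueness holds for every bounded potential, without
\eqref{eq:class} or \eqref{eq:apriori}. It does not, however large the weight.

\begin{theorem}\label{thm:bounded}
For every $n\ge1$ and every open ball $B\subset\R^n$, there are a bounded continuous real
potential $V$ and a nonzero solution $u$ of \eqref{eq:schr} such that both $u(\cdot,0)$ and
$u(\cdot,1)$ are supported in $B$.
\end{theorem}

Our examples for Theorem~\ref{thm:main} start from the critical free Gaussian. We let its
width vary slowly with the logarithm of the frequency, which produces a free wave away from
the origin. We then fill in a small ball and, as in \cite{FS}, use the continuity equation to
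make the potential real. For the converse we regard $\log\|e^{\lambda x_1}u(\cdot,t)\|_2$ as a
function of two variables. Heisenberg's inequality makes it an approximate subsolution of a
nonlinear elliptic equation on a quadrant. Both arguments lead to the Riccati form of
\eqref{eq:ode}.

Section~\ref{sec:construction} contains the construction, and Section~\ref{sec:converse}
completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:bounded} proves
Theorem~\ref{thm:bounded}. Section~\ref{sec:remarks} discusses finer weights and shows that,
for $n=1$, a real endpoint potential must depend on time.

\section{The construction}\label{sec:construction}

Throughout, $\eta$ is admissible and $q=8\eta/\pi^2$.

\subsection{The Riccati inequality}
We use the classical Riccati substitution \cite[Ch.~XI]{Hartman}. Part (b) of the next lemma
says that errors of size $\rho^{-3}$ do not affect condition (i).

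\begin{lemma}\label{lem:riccati}
\textup{(a)} If \eqref{eq:ode} is nonoscillatory, then $w_0'+w_0^2+q=0$ has a solution for
large $\rho$ with $w_0^{(j)}=O(\rho^{-1-j})$ for $j=0,1,2$.

\textup{(b)} Suppose that a real $C^1$ function $w_0$ satisfies
$w_0'+w_0^2+q\le C_0\rho^{-3}$ for large $\rho$. Then for each $A>0$ there is $a>0$ such that
$w=w_0+a\rho^{-2}$ satisfies
\begin{equation}\label{eq:strict}
  w'+w^2+q\le-A\rho^{-3}\qquad\text{for large }\rho .
\end{equation}
Moreover, \eqref{eq:ode} is nonoscillatory.
\end{lemma}

\begin{proof}
(a) A solution $\varphi$ that is positive on $[\rho_0,\infty)$ is concave there. Hence
$w_0=\varphi'/\varphi$ satisfies $0\le w_0\le(\rho-\rho_0)^{-1}$. The bounds on the
derivatives follow from $w_0'=-w_0^2-q$.

(b) Choose $\delta\in(0,\frac12)$ with $\rho^2q\ge3\delta$. For large $\rho$, the function
$v=\rho w_0$ satisfies $\rho v'\le v-v^2-2\delta$. Thus $\rho v'\le-\delta$ whenever
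$v\ge1-\delta$, so $v\le1-\delta$ from some point on. Consequently
\[
  w'+w^2+q\le(C_0-2\delta a)\rho^{-3}+a^2\rho^{-4},
\]
which gives \eqref{eq:strict} if $a$ is large. Finally, $\exp\int w$ is a positive solution of
$\varphi''+\tilde q\varphi=0$ with $\tilde q=-w'-w^2\ge q$. By Sturm's comparison theorem,
\eqref{eq:ode} is nonoscillatory.
\end{proof}

\subsection{The exterior wave}
For the rest of this section assume (i). Let $w=w_0+a\rho^{-2}$ be given by the two parts of
Lemma~\ref{lem:riccati}, with $A$ to be fixed in Lemma~\ref{lem:decay}. Beyond a point
depending on $A$, we have $|w^{(j)}|\le C\rho^{-1-j}$ for $j\le2$, with $C$ independent of
$A$.

Take a smooth function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For
large $L$, set
\[
  g_L(\zeta)=-\frac{\sqrt\pi}{4}\int_\R e^{-(\zeta-\rho')^2}\chi(\rho'/L)\,w(\rho')\,d\rho' .
\]
This function is entire and real on $\R$, and $|g_L|\le C/L$ on the strip
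$|\Im\zeta|\le\pi/2$. The kernel $\pi^{-1/2}e^{-(\zeta-\rho')^2}$ reproduces affine functions,
so Taylor's formula for $w$ gives
\begin{equation}\label{eq:g}
  g_L(\rho+is)=-\frac\pi4\bigl(w(\rho)+is\,w'(\rho)\bigr)+O(\rho^{-3}),
  \qquad|s|\le\frac\pi2 .
\end{equation}
Here $\rho$ must exceed a threshold depending on $A$ and $L$, but the implied constant depends
on neither.

For $\Re z>0$ let
\[
  G_z(x)=(2\pi)^{-n/2}\bigl(z/|x|\bigr)^{n/2-1}K_{n/2-1}(z|x|)
\]
be the decaying fundamental solution of $-\Delta+z^2$. The standard asymptotics of the
modified Bessel function give
\begin{equation}\label{eq:G}
  |\partial_x^\alpha G_z(x)|\le C_{\alpha,\delta}\,|z|^{n+|\alpha|}e^{-|x|\Re z}
  \qquad(|x|\ge\delta>0,\ \Re z\ge1).
\end{equation}
Put $\tau(t)=\frac12+i(t-\frac12)$. For $x\ne0$ and $\lambda\ge1$ define
\begin{equation}\label{eq:U}
  U_L(x,t)=\frac1{\pi i}\int_{\lambda-i\infty}^{\lambda+i\infty}
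  G_z(x)\exp\Bigl(z^2\bigl(\tau(t)+g_L(\log z)\bigr)\Bigr)\,z\,dz .
\end{equation}

\begin{lemma}\label{lem:wave}
For large $L$, the function $U_L$ is independent of $\lambda$ and is a smooth radial solution
of the free equation on $(\R^n\setminus\{0\})\times[0,1]$. Let
$U_\infty=(4\pi\tau)^{-n/2}e^{-|x|^2/(4\tau)}$. For all $\delta>0$ and all multi-indices
$\alpha$,
\[
  \sup_{|x|\ge\delta,\ 0\le t\le1}e^{|x|}\,\bigl|\partial_{x,t}^\alpha(U_L-U_\infty)\bigr|
  \longrightarrow0\qquad\text{as }L\to\infty .
\]
\end{lemma}

\begin{proof}
Since $\Re\tau=\frac12$ and $|g_L|\le C/L$, the integrand and its derivatives decay like a
Gaussian in $\Im z$, uniformly in large $L$ and locally uniformly in $\lambda$. So we may move
the contour and differentiate under the integral. The equation follows from
$\Delta G_z=z^2G_z$ for $x\ne0$.

If $g_L$ is replaced by $0$, then \eqref{eq:U} becomes the resolvent formula for the heat
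kernel $U_\infty$. Indeed, on the Fourier side,
\[
  \frac1{\pi i}\int_{\lambda-i\infty}^{\lambda+i\infty}\frac{z\,e^{\tau z^2}}{z^2+|\xi|^2}\,dz
  =e^{-\tau|\xi|^2}
\]
by the residue theorem and the oddness of the integrand. The convergence now follows from
\eqref{eq:G} and dominated convergence on the line $\Re z=1$.
\end{proof}

\subsection{Endpoint decay}

\begin{lemma}\label{lem:decay}
The constant $A$ can be chosen so that, for every large $L$ and every $x_0\in\R^n$,
\[
  |U_L(x,0)|=|U_L(x,1)|\le e^{-\Phi(x_0+x)-|x|}\qquad\text{for all sufficiently large }|x|.
\]
\end{lemma}

\begin{proof}
Since $g_L$ is real on $\R$, we have $U_L(x,0)=\overline{U_L(x,1)}$. So let $t=1$. In
\eqref{eq:U} take $\lambda=|x|/2$, and write $\ell=\log\lambda$ and
$z=\lambda+i(\mu-\lambda)$ with $\mu\in\R$. All constants below are independent of $A$, $L$
and $x_0$, once $|x|$ is large in terms of these. By \eqref{eq:G}, the integrand is at most
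$C(\lambda+|\mu|)^{n+1}e^{E(\mu)}$ in modulus, where
\[
  E(\mu)=-\lambda^2-\frac{\mu^2}2+(2\lambda\mu-\mu^2)\Re g+2\lambda(\lambda-\mu)\Im g,
  \qquad g=g_L(\log z).
\]

As $\log|z|\ge\ell$, \eqref{eq:g} gives $\Re g=O(\ell^{-1})$ and $\Im g=O(\ell^{-2})$ for all
$\mu$. Therefore $E\le-\lambda^2-\mu^2/4+C\lambda^2\ell^{-2}$. For a suitable constant $C_1$,
it follows that
\[
  E(\mu)\le-\lambda^2\bigl(1+\eta(\ell)+\ell^{-2}\bigr)-\mu^2/8
  \qquad\text{if }|\mu|\ge C_1\lambda/\ell .
\]

If $|\mu|\le C_1\lambda/\ell$, then $\log|z|=\ell+O(1)$ and $\arg z=-\pi/4+O(\ell^{-1})$. Hence
\[
  \Re g=-\frac\pi4w(\ell)+O(\ell^{-2}),\qquad\Im g=\frac{\pi^2}{16}w'(\ell)+O(\ell^{-3}).
\]
Maximizing over $\mu$ and then using \eqref{eq:strict}, we find
\begin{align*}
  E(\mu)&\le-\lambda^2-\frac{\mu^2}2-\frac\pi2\lambda\mu\,w(\ell)
     +\frac{\pi^2}8\lambda^2w'(\ell)+C_2\lambda^2\ell^{-3}\\
  &\le-\lambda^2+\frac{\pi^2}8\lambda^2\bigl(w'(\ell)+w(\ell)^2\bigr)+C_2\lambda^2\ell^{-3}\\
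  &\le-\lambda^2\bigl(1+\eta(\ell)+(A-C_2)\ell^{-3}\bigr).
\end{align*}
Admissibility gives $\Phi(x_0+x)\le\lambda^2(1+\eta(\ell)+C_3\ell^{-3})$. With $A=C_2+C_3+1$,
integration in $\mu$ yields
\[
  |U_L(x,1)|\le C\lambda^{n+2}\exp\bigl(-\Phi(x_0+x)-\lambda^2\ell^{-3}\bigr),
\]
which proves the lemma.
\end{proof}

\subsection{A small real potential}
It remains to modify $U_L$ near the origin.

\begin{proposition}\label{prop:glue}
Fix $\delta>0$. For large $L$ there are smooth functions $u_L$ and $V_L$ on $\R^n\times[0,1]$
satisfying \eqref{eq:schr}, with $V_L$ real, such that $u_L=U_L$ and $V_L=0$ for
$|x|\ge2\delta$. Moreover $u_L\not\equiv0$, and $V_L\to0$ in every $C^k$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Write $r=|x|$. Choose smooth radial functions $\omega$ and $\beta$ such that $\omega=1$ for
$r\le\delta$, $\omega=0$ for $r\ge2\delta$, $\beta$ is supported in $\delta<r<2\delta$, and
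$\int\beta=1$. Define the density
\[
  Q=\omega|U_\infty|^2+(1-\omega)|U_L|^2
    +\beta\int_{\R^n}(1-\omega)\bigl(|U_\infty|^2-|U_L|^2\bigr)\,dx .
\]
Then $\int Q\,dx=\int|U_\infty|^2dx$ is independent of $t$. We may therefore define a radial
current by either of the expressions
\[
  J(r,t)=-r^{1-n}\int_0^r\partial_tQ(s,t)\,s^{n-1}ds
        =r^{1-n}\int_r^\infty\partial_tQ(s,t)\,s^{n-1}ds .
\]
By local conservation of mass for free waves, the first expression equals
$2\Im(\overline{U_\infty}\partial_rU_\infty)$ for $r\le\delta$. The second equals
$2\Im(\overline{U_L}\partial_rU_L)$ for $r\ge2\delta$.

By Lemma~\ref{lem:wave}, $Q\to|U_\infty|^2$ in $C^\infty(\{r\le3\delta\}\times[0,1])$, so
$Q>0$ there for large $L$. Let $\phi_\infty$ be a smooth argument of $U_\infty$. Define $\phi$
for $r\le3\delta$ by
\[
  \partial_r\phi=\frac{J}{2Q},\qquad
  \phi=\phi_\infty+\operatorname{Arg}(U_L/U_\infty)\quad\text{at }r=3\delta .
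\]
For $r\le\delta$ the difference $\phi-\phi_\infty$ depends only on $t$, so $\phi$ is smooth at
the origin. Also $\phi\to\phi_\infty$ in $C^\infty$, and $\sqrt Q\,e^{i\phi}=U_L$ for
$2\delta\le r\le3\delta$.

Let $u_L=\sqrt Q\,e^{i\phi}$ for $r\le3\delta$, and $u_L=U_L$ elsewhere. The continuity
equation $\partial_tQ+\operatorname{div}(2Q\nabla\phi)=0$ holds by construction. Hence, for
$r\le3\delta$,
\[
  V_L:=\frac{i\partial_tu_L+\Delta u_L}{u_L}
  =-\partial_t\phi-|\nabla\phi|^2+\frac{\Delta\sqrt Q}{\sqrt Q}
\]
is real. It vanishes for $2\delta\le r\le3\delta$, and we extend it by zero. It tends to zero
in $C^\infty$ because, for $r\le3\delta$, $u_L$ tends to the nonvanishing free wave
$U_\infty$.
\end{proof}

\section{The converse}\label{sec:converse}

In this section $u$ and $V$ are as in Theorem~\ref{thm:main}(iii), and constants may depend on
them. By Duhamel's formula and Gronwall's inequality, $u(\cdot,t)\neq0$ for every $t$.

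\subsection{Exponential moments}
For $\lambda>0$ and $|p|\le\lambda$ define
\[
  m(\lambda,t)=\log\|e^{\lambda x_1}u(\cdot,t)\|_2,\qquad
  M(\lambda,p)=m\Bigl(\lambda,\frac12+\frac p{2\lambda}\Bigr).
\]
These functions are continuous, by \eqref{eq:apriori} and the inequality
$\|e^{\lambda x_1}h\|_2^2\le\|h\|_2\|e^{2\lambda x_1}h\|_2$. Put
\[
  \mathcal L_\theta=(1-\theta)\partial_\lambda^2+(1+\theta)\partial_p^2,
  \qquad|\theta|\le\tfrac12 .
\]
Linear exponential weights were used for this problem in \cite{KPV}, and the time derivatives
in the next proof are those of the logarithmic convexity method \cite[Lemma~2]{EKPV-JEMS}. The
additional step is to differentiate in $\lambda$ as well.

\begin{lemma}\label{lem:moments}
There are constants $\lambda_0$ and $C$ such that, for $\lambda>\lambda_0$ and $0\le t\le1$,
\begin{equation}\label{eq:mbound}
  -C\lambda\le m(\lambda,t)\le\lambda^2\bigl(1-\eta(\log\lambda)+C\log^{-3}\lambda\bigr).
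\end{equation}
Moreover, for $|\theta|\le\frac12$ there is a vector field $E_\theta$ with
$|E_\theta|\le C/\lambda$ such that
\begin{equation}\label{eq:elliptic}
  \mathcal L_\theta M\ge2\sqrt{1-\theta^2}-\frac C\lambda+\operatorname{div}E_\theta
\end{equation}
as distributions on $\{\lambda>\lambda_0,\ |p|<\lambda\}$.
\end{lemma}

\begin{proof}
\emph{Derivatives of $m$.}
Let $f=e^{\lambda x_1}u$ and $D=-i\partial_{x_1}$. Then
\[
  \partial_tf=i(\Delta+\lambda^2)f+2\lambda Df-iVf .
\]
Thus $F=e^{it(|\xi|^2-\lambda^2)}\widehat f$ satisfies
$(\partial_t-2\lambda\xi_1)F\in L^\infty_tL^2_\xi$. Multiply $F$ by a cutoff in $t$ and apply
Plancherel's theorem in $t$. This shows that $\partial_tF$ and $\xi_1F$ lie in
$L^2_{\rm loc}((0,1);L^2)$, locally uniformly in $\lambda>0$. Consequently $\int|F|^2d\xi$ and
$\int\xi_1|F|^2d\xi$ may be differentiated weakly in $t$ under the integral sign. It also
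follows that $e^{\lambda x_1}Du\in L^2_{\rm loc}((0,1);L^2)$ for every $\lambda>0$, which
justifies differentiation in $\lambda$.

Put $f_0=f/\|f\|_2$ and
\begin{gather*}
  P=\langle Df_0,f_0\rangle,\qquad\nu=\int\Im V\,|f_0|^2dx,\\
  X=\bigl(x_1-\langle x_1f_0,f_0\rangle\bigr)f_0,\qquad Y=(D-P)f_0 .
\end{gather*}
Differentiation in the variables $(\lambda,t)$ gives the following identities between locally
integrable functions:
\begin{equation}\label{eq:identities}
\begin{aligned}
  m_{\lambda\lambda}&=2\|X\|^2, &\qquad m_t&=2\lambda P+\nu,\\
  P_\lambda&=2\Re\langle X,Y\rangle, & P_t&=4\lambda\|Y\|^2+2\Im\langle Vf_0,Y\rangle .
\end{aligned}
\end{equation}

\emph{Proof of \eqref{eq:mbound}.}
We have $2\lambda P_t\ge-\frac12\|V\|_\infty^2$. So
$m-\int_0^t\nu+\frac14\|V\|_\infty^2t^2$ is convex in $t$, and \eqref{eq:weights} gives
\[
  m(\lambda,t)\le\max_{j=0,1}m(\lambda,j)+C\le\sup_x\bigl(\lambda|x|-\Phi(x)\bigr)+C .
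\]
If $|x|\notin[\lambda,3\lambda]$, then $\lambda|x|-\Phi(x)\le\frac34\lambda^2$. Otherwise
$\eta(\log(e+|x|))=\eta(\log\lambda)+O(\log^{-3}\lambda)$. Maximizing the resulting quadratic
in $|x|$ gives the upper bound. The set $\{u(\cdot,t):0\le t\le1\}$ is compact in
$L^2\setminus\{0\}$, so $\inf_t\|u(\cdot,t)\|_{L^2(|x|<R)}>0$ for some $R$. This gives the
lower bound.

\emph{Proof of \eqref{eq:elliptic}.}
We pass to the variables $(\lambda,p)$ and put $\sigma=p/\lambda$. Then
$\partial_p=(2\lambda)^{-1}\partial_t$, and differentiation in $\lambda$ at fixed $t$ becomes
$Z=\partial_\lambda+\sigma\partial_p$. Since $Z\sigma=0$,
\[
  M_{\lambda\lambda}=Z^2M-2\sigma ZM_p+\sigma^2M_{pp}.
\]
Let $\nu_1=\nu/(2\lambda)$ and $\mathcal R=\lambda^{-1}\Im\langle Vf_0,Y\rangle$. By
\eqref{eq:identities}, $M_p=P+\nu_1$ and
\begin{align*}
  M_{pp}&=2\|Y\|^2+\mathcal R+\partial_p\nu_1,\\
  M_{\lambda\lambda}&=2\|X-\sigma Y\|^2+\sigma^2\mathcal R+(\sigma^2\partial_p-2\sigma Z)\nu_1 .
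\end{align*}
We have $|\sigma|\le1$ and $|\nabla\sigma|+|\nu_1|\le C/\lambda$. So the terms containing
$\nu_1$ have the form $\operatorname{div}O(\lambda^{-1})+O(\lambda^{-2})$.

The commutation relation $[x_1,D]=i$ gives $|\Im\langle X-\sigma Y,Y\rangle|=\frac12$, and
hence Heisenberg's inequality $\|X-\sigma Y\|\,\|Y\|\ge\frac12$. Therefore
\[
  S:=2(1-\theta)\|X-\sigma Y\|^2+2(1+\theta)\|Y\|^2\ge2\sqrt{1-\theta^2}\ge1 .
\]
In particular $\|Y\|\le S^{1/2}\le S$. So the terms of $\mathcal L_\theta M$ without $\nu_1$
add up to at least $(1-2\|V\|_\infty/\lambda)S$. For large $\lambda$ this is at least
$2\sqrt{1-\theta^2}-C/\lambda$.
\end{proof}

\subsection{A subharmonic function on a quadrant}
Define
\[
  \Gamma(T)=\max_{|\theta|\le1/2}\bigl(\theta T+2\sqrt{1-\theta^2}-2\bigr).
\]
This function is even, convex and positive for $T\ne0$. It grows linearly at infinity and
equals $\sqrt{4+T^2}-2$ for $|T|\le1$.

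\begin{lemma}\label{lem:Psi}
For some $\lambda_1$ there is a smooth function $\Psi$ on
$\{\lambda\ge\lambda_1,\ |p|\le\lambda\}$, even in $p$, such that $|\Psi|\le C\lambda^2$ and
\begin{align}
  \Delta\Psi&\ge\Gamma(\Psi_{\lambda\lambda}-\Psi_{pp}),\label{eq:Psi1}\\
  \Psi(\lambda,\pm\lambda)&\le-\lambda^2\bigl(\eta(\log\lambda)-C\log^{-3}\lambda\bigr).
  \label{eq:Psi2}
\end{align}
\end{lemma}

\begin{proof}
Let $j\ge0$ be a smooth function with integral one, supported in the unit disc. Set
\[
  N(\lambda,p)=(M*j)(\lambda+2,p)+C_0\sqrt{\lambda^2+p^2}.
\]
The shift makes $N$ smooth up to the rays $p=\pm\lambda$. Convolution turns the divergence in
\eqref{eq:elliptic} into an $O(\lambda^{-1})$ term, while
$\mathcal L_\theta\sqrt{\lambda^2+p^2}\ge1/(3\lambda)$. So if $C_0$ is large, then
$\mathcal L_\theta N\ge2\sqrt{1-\theta^2}$ for all $|\theta|\le\frac12$. Let
\[
  \Psi(\lambda,p)=\tfrac12\bigl(N(\lambda,p)+N(\lambda,-p)\bigr)-\tfrac12(\lambda^2+p^2).
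\]
Then $\mathcal L_\theta\Psi\ge2\sqrt{1-\theta^2}-2$ for all these $\theta$, which is
\eqref{eq:Psi1}. The other bounds follow from \eqref{eq:mbound}.
\end{proof}

\subsection{Nonoscillation and conclusion}
We now average over arcs, as in Carleman's approach to Phragm\'en--Lindel\"of theorems. The
right side of \eqref{eq:Psi1} supplies the quadratic term of the Riccati inequality.

\begin{proposition}\label{prop:PL}
If a function $\Psi$ as in Lemma~\ref{lem:Psi} exists, then \eqref{eq:ode} is nonoscillatory.
\end{proposition}

\begin{proof}
Write $\lambda+ip=e^{\rho+is}$ with $s\in I=[-\pi/4,\pi/4]$, and let $\partial=\partial_\rho$.
After multiplying by a cutoff in $\rho$, we may assume that $\Psi=e^{2\rho}\psi(\rho,s)$, where
$\psi$ is smooth and bounded on $\R\times I$, even in $s$, and zero for $\rho\le0$. The
inequalities \eqref{eq:Psi1} and \eqref{eq:Psi2} still hold for $\rho\ge\rho_1$, with $\rho_1$
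large. In particular
\[
  b(\rho):=-\psi(\rho,\pi/4)\ge\tfrac12\eta(\rho)-C\rho^{-3}>0\qquad(\rho\ge\rho_1).
\]

\emph{Step 1: the angular profile of $\psi$.}
For odd $k\ge1$ let $h_k(\rho)=\int_I\psi\cos2ks\,ds$. Since
$\Delta\Psi=((\partial+2)^2+\partial_s^2)\psi$, integration by parts gives
\begin{equation}\label{eq:hk}
  \bigl((\partial+2)^2-4k^2\bigr)h_k=\mu_k:=\int_I\Delta\Psi\,\cos2ks\,ds+4k\sin(k\pi/2)\,b .
\end{equation}
We have $|\cos2ks|\le k\cos2s$ on $I$, and $\Delta\Psi,b\ge0$ for $\rho\ge\rho_1$. Hence, for a
suitable $C$,
\[
  |\mu_k|\le k\mu_*\quad\text{on }\R,\qquad\text{where }\mu_*=\mu_1+C\mathbf 1_{[0,\rho_1]}.
\]

Let $y=h_1'+4h_1$, so that $y'=\mu_1$. Then $y$ is eventually increasing, and
$\int_\rho^{\rho+1}y$ is bounded because $h_1$ is. It follows that $y$ is bounded and that
$\mu_*\in L^1(\R)$. From $h_1''+4h_1'=\mu_1$ we get
\[
  |h_1-y/4|=|h_1'|/4\le\tfrac14e^{-4|\cdot|}*\mu_* .
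\]
For $k\ge3$, the only bounded solution of \eqref{eq:hk} is the convolution of $\mu_k$ with
$-(4k)^{-1}e^{-2\rho-2k|\rho|}$. Thus $|h_k|\le\frac14e^{-2(k-1)|\cdot|}*\mu_*$.

The functions $\cos2ks$ with $k$ odd form an orthogonal basis of the even functions in
$L^2(I)$, each with squared norm $\pi/4$. Parseval's identity and Minkowski's inequality now
give
\begin{equation}\label{eq:profile}
  \Bigl\|\psi(\rho,\cdot)-\frac{y(\rho)}\pi\cos2s\Bigr\|_{L^2(I)}\le(K_0*\mu_*)(\rho),
  \qquad K_0(\rho)=C|\rho|^{-1/2}e^{-2|\rho|}.
\end{equation}

\emph{Step 2: the average of $\Psi_{\lambda\lambda}-\Psi_{pp}$.}
Let $T(\rho)=\int_I(\Psi_{\lambda\lambda}-\Psi_{pp})\cos2s\,ds$. The measure $\cos2s\,ds$ has
mass one on $I$. So \eqref{eq:Psi1}, \eqref{eq:hk} and Jensen's inequality give
\begin{equation}\label{eq:jensen}
  \mu_1\ge\Gamma(T)+2\eta-C\rho^{-3}\qquad(\rho\ge\rho_1).
\end{equation}
In particular $|T|\le C(1+\mu_*)$ on $\R$. On the other hand,
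\[
  \Psi_{\lambda\lambda}-\Psi_{pp}
  =\Re\bigl[e^{-2is}(\partial-i\partial_s)(\partial+2-i\partial_s)\psi\bigr].
\]
At the ends of $I$, the function $e^{-2is}\cos2s=\frac12(1+e^{-4is})$ vanishes and has a purely
imaginary derivative. Integration by parts therefore leaves no boundary terms in the real
part, and
\begin{equation}\label{eq:T}
  T=\tfrac12\partial(\partial+2)\int_I\psi\,ds
   +\tfrac12(\partial+4)(\partial+6)\int_I\psi\cos4s\,ds .
\end{equation}
By \eqref{eq:profile}, the two integrals equal $y/\pi$ and $y/(3\pi)$ respectively, up to
errors $O(K_0*\mu_*)$.

Let $K(\rho)=1/(\pi\cosh\rho)$. It has integral one, and $|K'|+|K''|+K*K_0\le CK$. Put
$v=K*y$, so that $|v'|+|v''|\le CK*\mu_*$. We convolve \eqref{eq:T} with $K$, letting the
derivatives fall on $K$ in the error terms. This gives
\begin{equation}\label{eq:KT}
  K*T=\frac4\pi v+O(K*\mu_*).
\end{equation}

\emph{Step 3: the Riccati inequality.}
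From here on $\rho$ is large. Convolve \eqref{eq:jensen} with $K$; the interval $[0,\rho_1]$
contributes only $O(e^{-\rho})$. By Jensen's inequality and the admissibility of $\eta$,
\begin{equation}\label{eq:v}
  v'\ge\Gamma(K*T)+2\eta-C\rho^{-3}.
\end{equation}
Thus $v'\ge c\rho^{-2}$, and so $K*\mu_*=v'+O(e^{-\rho})\le2v'$. Since $\mu_*\in L^1$, we also
have $v'\to0$. Then \eqref{eq:v} forces $K*T\to0$, and \eqref{eq:KT} forces $v\to0$. As $v$ is
increasing, it is negative.

By \eqref{eq:KT} and the convexity of $\Gamma$,
\[
  \Gamma(K*T)\ge\Gamma(4v/\pi)-C|v|v'\ge\frac4{\pi^2}v^2-Cv^4-C|v|v' .
\]
Inserting this in \eqref{eq:v}, we obtain
\begin{equation}\label{eq:almost}
  (1+C|v|)\,v'\ge\frac4{\pi^2}v^2-Cv^4+2\eta-C\rho^{-3}.
\end{equation}
In particular $v'\ge cv^2$, that is, $(1/|v|)'\ge c$. Hence $v=O(\rho^{-1})$. With this bound,
\eqref{eq:almost} becomes
\[
  v'\ge\frac4{\pi^2}v^2+2\eta-C\rho^{-3}.
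\]
So $w_0=-4v/\pi^2$ satisfies $w_0'+w_0^2+q\le C\rho^{-3}$, and Lemma~\ref{lem:riccati}(b)
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i), and let $B$ have center $x_0$ and radius $3\delta$. Take $u_L$ and $V_L$ from
Proposition~\ref{prop:glue}, with $L$ so large that $\|V_L\|_{C^k}<\varepsilon$. Set
$u(x,t)=u_L(x-x_0,t)$ and $V(x,t)=V_L(x-x_0,t)$. Lemma~\ref{lem:wave} shows that
$u\in C^\infty([0,1];\mathcal S)$, and Lemma~\ref{lem:decay} gives \eqref{eq:weights}. This
proves (ii).

A solution as in (ii) satisfies \eqref{eq:apriori} by \eqref{eq:persist}, so (ii) implies
(iii). Finally, (iii) implies (i) by Lemma~\ref{lem:Psi} and Proposition~\ref{prop:PL}.
\end{proof}

\section{Potentials without decay}\label{sec:bounded}

We take two free waves, one compactly supported at time $0$ and the other at time $1$. We then
join them by the classical binary Darboux transformation \cite{MS} generated by their
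difference.

\subsection{Two free waves}
Let $n=1$ and $0<\delta\le1$. Let $f(x)=x|x|\chi(x)$, where now $\chi$ is real, even, smooth,
supported in $[-\delta,\delta]$ and equal to $1$ near $0$. Define
\[
  u_+(\cdot,t)=e^{it\partial_x^2}f,\qquad u_-(x,t)=\overline{u_+(x,1-t)},\qquad
  \psi=u_+-u_- .
\]
These are odd free waves, smooth for $0<t<1$. They belong to $C([0,1];H^2)$, so they and their
first $x$-derivatives are bounded and continuous on $\R\times[0,1]$. Put
\[
  \Theta(x,t)=\int_x^\infty|\psi(y,t)|^2\,dy .
\]

\begin{lemma}\label{lem:tails}
Uniformly for $x\ge0$ and $0\le t\le1$,
\[
  |u_\pm|\le C(1+x)^{-3},\qquad|\partial_xu_\pm|\le C(1+x)^{-2},\qquad\Theta\ge c(1+x)^{-5}.
\]
\end{lemma}

\begin{proof}
Let $x\ge2$ and $t>0$. In the formula $u_+=(4\pi it)^{-1/2}\int e^{i(x-y)^2/4t}f(y)\,dy$ we
integrate by parts, using
\[
  e^{i(x-y)^2/4t}=\frac{2it}{x-y}\,\partial_ye^{i(x-y)^2/4t}.
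\]
Each step gains a factor $O(t/x)$. The functions $f$ and $f'$ are continuous, and $f''$ has a
single jump, of size $4$, at the origin. So the first contribution from $y=0$ appears at the
third step. After four steps we obtain
\[
  u_+(x,t)=c_0\,t^{5/2}x^{-3}e^{ix^2/4t}+O(x^{-4}),\qquad c_0\ne0 .
\]
Two steps applied to $f'$ give $\partial_xu_+=O(x^{-2})$. At $t=0$ these formulas hold
trivially, with the leading term read as zero. This proves the upper bounds.

For $0<t<1$, the leading term of $u_+\overline{u_-}$ has phase $x^2/(4t(1-t))$, whose
derivative is at least $2x$. Its integral over $(x,\infty)$ is therefore $O(x^{-7})$. Hence,
uniformly in $t\in[0,1]$,
\[
  \Theta=\tfrac15|c_0|^2\bigl(t^5+(1-t)^5\bigr)x^{-5}+O(x^{-6}).
\]
This gives the lower bound for large $x$. It extends to all $x\ge0$ because $\Theta$ is
nonincreasing in $x$.
\end{proof}

\subsection{The Darboux transformation}

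\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
First let $n=1$. For $x\ge0$ and $\phi\in\{\psi,u_+\}$ put
$I_\phi=\int_x^\infty\overline\psi\phi\,dy$, so that $I_\psi=\Theta$. Define
\begin{equation}\label{eq:darboux}
  h=\frac\psi\Theta,\qquad u=u_+-h\,I_{u_+},\qquad
  V=2\,\partial_x(h\overline\psi)=\frac{2\,\partial_x|\psi|^2}{\Theta}+\frac{2|\psi|^4}{\Theta^2}.
\end{equation}
The potential $V$ is real. By Lemma~\ref{lem:tails}, $u$ and $V$ are continuous on
$[0,\infty)\times[0,1]$, $V$ is bounded, and $|u|\le C(1+x)^{-3}$.

\emph{The equation.}
Let $\mathcal P=i\partial_t+\partial_x^2$ and $0<t<1$. We integrate the identity
\[
  \partial_t(\overline\psi\phi)=i\,\partial_x(\overline\psi\phi_x-\overline\psi_x\phi)
\]
over $(x,\infty)$. The flux at infinity vanishes by Lemma~\ref{lem:tails}, and we find
$\mathcal PI_\phi=-2\overline\psi_x\phi$. Together with $\partial_xI_\phi=-\overline\psi\phi$,
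this gives
\[
  \mathcal P(hI_\phi)=I_\phi\,\mathcal Ph-V\phi .
\]
For $\phi=\psi$ the left side is $\mathcal P\psi=0$, so $\mathcal Ph=Vh$. For $\phi=u_+$ we
then get $\mathcal Pu=Vu$.

Since $u(0,t)=0$, the odd extension of $u$ is $C^1$ and piecewise smooth for $0<t<1$. It
belongs to $C([0,1];L^2(\R))$ and solves \eqref{eq:schr} with the even extension of $V$.

\emph{The supports.}
At $t=0$ we have $u_+=0$ on $[\delta,\infty)$, so $I_{u_+}=0$ and $u=0$ there. At $t=1$ we have
$u_-=0$ on $[\delta,\infty)$, so $\psi=u_+$, $I_{u_+}=\Theta$, and again $u=0$ there.

\emph{Nontriviality.}
Suppose that $u(\cdot,0)=0$. Since $\partial_x(I_{u_+}/\Theta)=-\overline\psi u/\Theta$, the
ratio $I_{u_+}/\Theta$ is then a constant $c_1$ at $t=0$. So $f=c_1\psi(\cdot,0)$ on
$(0,\infty)$. This is impossible, because $f$ is nonzero and compactly supported, while
$\Theta(x,0)>0$ for all $x\ge0$.

In dimension $n$, the product $\prod_ju(x_j,t)$ solves \eqref{eq:schr} with the bounded real
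potential $\sum_jV(x_j,t)$. At times $0$ and $1$ it is supported in $[-\delta,\delta]^n$. For
small $\delta$, a translate of this cube lies in $B$.
\end{proof}

\section{Remarks}\label{sec:remarks}

\begin{remark}[Finer weights]
Theorem~\ref{thm:main} also decides the cases beyond the critical constant of
Corollary~\ref{cor:const}. For example, suppose that for large $\rho$
\[
  \eta(\rho)=\frac{\pi^2}{32\rho^2}\Bigl(1+\frac{\kappa'}{\log^2\rho}\Bigr).
\]
The substitution $\varphi=\sqrt\rho\,\tilde\varphi(s)$ with $s=\log\rho$ turns \eqref{eq:ode}
into $\tilde\varphi''+\kappa'\tilde\varphi/(4s^2)=0$. So examples exist exactly when
$\kappa'\le1$. Repeating the substitution gives the sharp constant at every order of iterated
logarithm.
\end{remark}

\begin{remark}[Time-independent potentials]
The survey \cite{EKPV-BAMS} also raises the question of sharpness for time-independent
potentials. In one dimension there is no endpoint example of this kind: \emph{if $n=1$ and
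$V=V(x)$ is real and bounded, then \eqref{eq:gauss} with $\gamma=\frac14$ implies $u\equiv0$.}
The proof is Hardy's argument, with generalized eigenfunctions in place of exponentials;
compare \cite{JLMP} for the discrete equation.

Let $\varphi(x,z)$ solve $-\varphi''+V\varphi=z\varphi$, with Cauchy data $(1,0)$ or $(0,1)$ at
$x=0$. For $z=k^2$ with $|k|\ge1$, Gronwall's inequality gives $|\varphi|\le e^{a|x|}$, where
$a=|\Im k|+\|V\|_\infty/|k|$. By \eqref{eq:persist} and the equation,
$F(z,t)=\int u(x,t)\varphi(x,z)\,dx$ is entire in $z$ and satisfies $F(z,1)=e^{-iz}F(z,0)$. For
$j=0,1$,
\[
  |F(z,j)|\le e^{a^2}\int_\R e^{x^2/4}|u(x,j)|\,e^{-(|x|-2a)^2/4}\,dx,
  \qquad a^2\le\frac{|z|-\Re z}2+C .
\]
The integral is bounded and tends to zero as $a\to\infty$. Hence the entire function
\[
  H(z)=e^{(1-i)z/2}F(z,0)=e^{(1+i)z/2}F(z,1)
\]
satisfies $|H(z)|\le Ce^{(|z|-|\Im z|)/2}$ and tends to zero along the imaginary axis.

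For $\varepsilon>0$, we have $|e^{-\varepsilon z}H(z)|\le C$ in two thin sectors of the right
half-plane adjoining the imaginary axis. The remaining sector has opening less than $\pi$, so
the same bound holds there by the Phragm\'en--Lindel\"of principle. Letting $\varepsilon\to0$,
and arguing likewise in the left half-plane, we see that $H$ is bounded. Thus $H\equiv0$. This
holds for both choices of $\varphi$, so $u(\cdot,0)=0$ by the Parseval identity for the
eigenfunction expansion on the line \cite[Ch.~9]{CL}.

We do not know whether the same statement holds for $n\ge2$.
\end{remark}

\end{document}
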